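\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\N}{\mathbb N}
\newcommand{\Ev}{\mathsf E}
\newcommand{\Ad}{\mathsf A}
\newcommand{\PP}{\mathcal P}
\newcommand{\RR}{\mathcal R}
\newcommand{\DD}{\mathcal D}
\newcommand{\Aut}{\mathcal A}
\newcommand{\Sep}{\mathcal S}
\newcommand{\zero}{\mathbf 0}
\newcommand{\one}{\mathbf 1}
\newcommand{\link}{\mathsf{link}}
\newcommand{\bit}{\mathrm{bit}}
\newcommand{\free}{\mathsf{free}}
\newcommand{\gone}{\mathsf{gone}}

\title{The alternating and weak index problems\\ for regular languages of infinite trees are undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that no algorithm decides whether a regular language of infinite trees is recognised by an alternating parity automaton of a given index. This holds for every fixed index with at least three priorities. In particular, the least alternation depth needed to express a property in the modal $\mu$-calculus is not computable. We also prove that membership in each finite level of the weak index hierarchy and of the Borel hierarchy is undecidable from the third level on. Both results start from a partial order, defined by a tree automaton, whose height is finite exactly when a given counter machine halts.
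\end{abstract}

\section{Introduction}

The \emph{membership problem} for a class of languages asks whether a given regular language belongs to that class. Over infinite trees, the central classes are obtained by restricting the \emph{index} of a parity automaton, that is, the interval $(i,j)$ of priorities that it may use. There are three classical \emph{index problems}, according to whether the automaton is nondeterministic, alternating, or weak alternating~\cite{FMS}. This paper is about the last two.

The alternating index measures the nesting of least and greatest fixpoints. Automata with $n$ consecutive priorities correspond to the levels $\Sigma^\mu_n$ and $\Pi^\mu_n$ of the modal $\mu$-calculus~\cite{Wilke}. This hierarchy is strict~\cite{Bradfield,Arnold}, and deciding its levels is a long-standing problem. Algorithms are known for the levels without fixpoint alternation~\cite{Otto,KW,Walukiewicz}. Further cases have been solved by restricting the input, to deterministic automata~\cite{NW}, game automata~\cite{FMS}, or B\"uchi automata~\cite{CKLV,SW,LQ}.

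The weak index is tied to topology: a language of weak index $(0,n)$ lies in the Borel class $\mathbf\Pi^0_n$~\cite{DM}. Both classes are decidable for $n\le 2$~\cite{KW,Walukiewicz,CMS}. The weak index is computable for deterministic and game languages~\cite{Murlak,FMS}. For B\"uchi languages, the algorithms of~\cite{CKLV,SW} decide whether \emph{some} weak automaton exists, but they do not find its least index.

Membership is a special case of \emph{separability}, where one seeks a language in the class that contains one given language and avoids another. Clemente and Skrzypczak~\cite{CS} solved this problem for deterministic and game automata of every index, with exponential bounds on the running time and on the separator. They raised the question of treating other classes of separators. Game automata are a restricted form of alternating automata. We show that without the restriction even membership is undecidable.

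\begin{theorem}\label{thm:alt}
Fix an index $(i,j)$ with $j-i\ge2$. It is undecidable whether a regular language of infinite binary trees is recognised by an alternating parity automaton of index $(i,j)$.

Fix $n\ge3$. It is undecidable whether a formula of the modal $\mu$-calculus is equivalent, over all transition systems, to a formula in $\Sigma^\mu_n$. The same holds for $\Pi^\mu_n$.
\end{theorem}

\begin{theorem}\label{thm:weak}
Fix $n\ge3$. It is undecidable whether a regular language of infinite binary trees has weak index $(0,n)$, and whether it belongs to $\mathbf\Pi^0_n$. This holds even if the language is given by a weak alternating automaton.
\end{theorem}

The reduction behind Theorem~\ref{thm:alt} has an arbitrarily large gap: for every $k$, one cannot tell languages of index $(1,3)$ from languages that need more than $k$ priorities. The threshold in Theorem~\ref{thm:weak} is optimal, by the results quoted above. We make no claim about the nondeterministic index, or about alternating automata with two priorities.

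The idea for Theorem~\ref{thm:alt} is as follows. A parity game is easy to solve if side subtrees spell out a winning strategy and the automaton can read them. In our languages, the bits in the side subtrees are themselves outcomes of games of the same kind. A well-foundedness condition lets an automaton with three priorities use such bits recursively, provided that it uses them \emph{positively}. We encode strategies by elements of a partial order built from a counter machine. If the order has finite height, positive access is enough to find the winner. If it has long chains, every automaton confuses two comparable elements, and this confusion can be propagated through the whole recursion.

\subparagraph{Related works.}
Kuperberg, Niwi\'nski, Parys, and Skrzypczak~\cite{KNPS} recently showed that monadic second-order logic (MSO) with an index quantifier is undecidable on trees. Their quantifier has parameters, and they list the index problems themselves as open. Undecidable separability problems are known for tree-walking automata~\cite{Bojanczyk} and for automatic relations~\cite{BFM}.

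Several ideas below have earlier sources. Games whose side subtrees dictate the strategy were introduced by Skrzypczak~\cite{Skrzypczak}, to show that unambiguous languages have unbounded index. Defeating positive formulas by long zigzags of comparable objects, and using a height function when zigzags are short, is the scheme of Kuperberg's undecidability proof for positive first-order logic on words~\cite{Kuperberg}. Our realisable words are analogous to the chains of Place and Zeitoun~\cite{PZ}. Restarting a machine on a budget that cannot grow is familiar from lossy counter machines~\cite{Mayr}. Section~\ref{sec:weak} uses alternating chains, as in the study of Boolean combinations of open sets~\cite{BP}, and Skurczy\'nski's way of climbing the Borel hierarchy~\cite{Skurczynski}.

\subparagraph{Outline.}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:chains} builds the partial order and Section~\ref{sec:lang} the languages. Sections~\ref{sec:sep} and~\ref{sec:insep} treat halting and non-halting machines, respectively. Section~\ref{sec:weak}, which does not depend on Sections~\ref{sec:lang}--\ref{sec:insep}, deals with weak automata. The two theorems are derived in Section~\ref{sec:undec}.

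\section{Preliminaries}\label{sec:prelim}

To treat binary trees and transition systems together, we allow a node to have several children in one direction. An \emph{alphabet} is a finite set of letters, each with a finite set of \emph{directions}. A \emph{wide tree} is a countable rooted tree, labelled by letters, in which the children of a node with letter $a$ are partitioned into nonempty sets of \emph{$d$-children}, one set for each direction $d$ of $a$. It is a \emph{tree} if all these sets are singletons.

A \emph{selection} of a wide tree is a tree obtained by keeping, from the root down, one child in each direction. All selections are finite if and only if there is no infinite branch. For a set $R$ of words of directions, an \emph{$R$-subtree} is the subtree at a node reached from the root by a word in $R$. We read a branch as a sequence of letters and directions, padded with a dummy symbol if it is finite.

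\subsection{Automata}

An \emph{automaton} has a finite set of states with priorities in $\N$, an initial state, and a transition function $\delta$. Here $\delta(q,a)$ is a positive Boolean combination, possibly \emph{true} or \emph{false}, of atoms $\langle d\rangle q'$ and $[d]q'$, where $d$ is a direction of $a$. Acceptance is defined by the usual game. Eve resolves disjunctions and picks the $d$-child in $\langle d\rangle q'$. Adam resolves conjunctions and picks the $d$-child in $[d]q'$. Eve wins if the play reaches \emph{true}, or if it is infinite and the largest priority seen infinitely often is even.

An automaton has \emph{index} $(i,j)$ if its priorities lie in $\{i,\dots,j\}$, and a language has index $(i,j)$ if such an automaton recognises it. These classes are closed under finite unions and intersections, and do not change when both bounds are shifted by~$2$. The \emph{dual} automaton swaps the players and adds $1$ to the priorities. It recognises the complement.

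Automata effectively recognise all bisimulation-invariant MSO properties of wide trees~\cite{JW}. They translate effectively to and from the $\mu$-calculus. The level $\Sigma^\mu_n$ (resp.\ $\Pi^\mu_n$) corresponds to $n$ consecutive priorities of which the largest is odd (resp.\ even)~\cite{Wilke}.

\begin{lemma}\label{lem:basic}\leavevmode
\begin{enumerate}
\item If $W$ is $\omega$-regular, then ``every branch is in $W$'' has index $(0,1)$, and hence $(1,3)$.
\item Let $K_1,\dots,K_n$ be pairwise disjoint languages of index $(1,3)$. Call a wide tree \emph{covered} if each of its subtrees lies in some $K_i$, and in that case decorate each node with the corresponding $i$. If $K$ has index $(1,3)$, then so does the set of covered wide trees whose decoration is in $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), Adam chooses a branch and a run of a nondeterministic B\"uchi automaton for the complement of $W$. For (2), intersect two automata. In the first, Adam descends with priority $2$ and may at any node start an automaton for $\bigcup_iK_i$. The second simulates an automaton for $K$. At each node Eve names the decoration $i$, and Adam may abandon the simulation and start an automaton for $K_i$.
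\end{proof}

\subsection{Game languages}

Consider trees over the binary letters $(o,i)$, where $o\in\{\Ev,\Ad\}$ is the owner of the node, Eve or Adam, and $i\in\{0,\dots,k+1\}$ is its priority. Such a tree is a parity game. We use the strictness of the hierarchy in the following form.

\begin{theorem}[\cite{Arnold}]\label{thm:strict}
The set of these trees that are won by Eve does not have index $(1,k+2)$.
\end{theorem}

In particular, this set is not a Boolean combination of languages of index $(0,k)$.

\subsection{Weak automata}

An automaton is \emph{weak} if priorities never decrease along transitions. Let $\Pi^w_n$ and $\Sigma^w_n$ be the classes of tree languages recognised by weak automata with priorities in $\{0,\dots,n-1\}$ and $\{1,\dots,n\}$, respectively. Traditionally the constants \emph{true} and \emph{false} are charged one more priority, so these are the classes of \emph{weak index} $(0,n)$ and $(1,n+1)$. Each consists of the complements of the other, and $\Pi^w_n\subseteq\mathbf\Pi^0_n$~\cite{DM}.

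\subsection{Binary trees and transition systems}\label{sec:enc}

Number the directions of each letter. A full binary tree codes a tree as follows: the root codes the root, and if $u$ codes a node then $u1^d0$ codes its $d$-th child. Other nodes are ignored. An automaton on trees can be run on codes with the same priorities.

Conversely, choose for each tree the code whose ignored nodes all carry one fixed letter. An automaton on these codes can be run on trees with the same priorities. The constant subtrees are replaced by \emph{true} or \emph{false}, and the boundedly many steps between coding nodes are summarised by their largest priority. Both translations preserve weakness, and coding and decoding are continuous. Thus passing from a language of trees to the set of all its codes changes neither its index, nor its weak index, nor its Borel class.

Similarly, a wide tree becomes a transition system when each node is labelled by its letter and by the direction leading to it. A safety automaton checks that a transition system unfolds to such a labelled tree, and automata translate both ways without changing priorities. Countability is harmless, by the finite model property of the $\mu$-calculus.

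\section{Chains of tokens}\label{sec:chains}

Fix a deterministic counter machine $M$, started with all counters at zero. Each control state has either one transition $\mathsf{inc}(c)$, or two transitions $\mathsf{dec}(c)$ and $\mathsf{zero}(c)$, or none. Halting is undecidable~\cite{Minsky}. By adding a counter that counts steps, we assume that if $M$ does not halt then the sum of its counters is unbounded.

We use the transitions of $M$ as letters. Increments and decrements have two directions, $\mathsf{next}$ and $\mathsf{restart}$. Zero tests have only the direction $\mathsf{next}$. There is one more letter for leaves. In a finite tree over these letters, a \emph{track} is a path that starts at the root or at a $\mathsf{restart}$-child and follows $\mathsf{next}$ down to a leaf. The tree is a \emph{board} if every track spells a path from the initial state in the control graph of $M$.

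A \emph{token} on a board assigns to each node a \emph{sign} in $\{-,0,+\}$ and a \emph{place}, which is $\free$, $\gone$, or a counter. The token \emph{moves} at the nodes where its sign is $0$. It must obey the following rules.
\begin{itemize}
\item It is $\free$ at the root, and it is not $\free$ at any leaf.
\item At $\mathsf{inc}(c)$ it may move only if it is $\free$, and then its place at the $\mathsf{next}$-child is $c$. At $\mathsf{dec}(c)$ it may move only if its place is $c$, and then it is $\free$ at the $\mathsf{next}$-child. It moves nowhere else. If it does not move, it keeps its place at the $\mathsf{next}$-child.
\item At $\mathsf{zero}(c)$ its place is not $c$.
\item At the $\mathsf{restart}$-child of $u$, it is $\gone$ if it moves at $u$ or is $\gone$ at $u$. Otherwise it is $\free$ there.
\end{itemize}
For tokens $X,Y$ on the same board, write $X\prec Y$ if at every node $X$ has sign $-$ or $Y$ has sign $+$. This relation is transitive. It is irreflexive, because every token moves somewhere on the track of the root. In a chain $X_1\prec\dots\prec X_n$, at most one token moves at each node.

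\begin{lemma}\label{lem:chains}
The lengths of chains, over all boards, are bounded if and only if $M$ halts.
\end{lemma}

\begin{proof}
Suppose that $M$ halts, and let $m$ bound the sum of the counters during its run. Take a chain of length $n$. Among the nodes that start a track and at which no token of the chain is $\gone$, choose a deepest one; the root is such a node. All $n$ tokens are $\free$ there.

At every increment or decrement on this track some token of the chain moves, since otherwise the $\mathsf{restart}$-child would be a deeper choice. So exactly one moves. By induction along the track, it spells a prefix of the run of $M$, and the value of each counter $c$ is the number of tokens with place $c$. At the leaf no token is $\free$ or $\gone$. Hence $n\le m$.

Suppose that $M$ does not halt, and fix $n$. By induction on $|I|$, for $I\subseteq\{1,\dots,n\}$, we build a board with labellings $X_1\prec\dots\prec X_n$ that obey the rules, except that $X_i$ starts as $\gone$ when $i\notin I$. The track of the root follows the run of $M$ until the sum of the counters first equals $|I|$. For $I=\emptyset$ it is a single leaf.

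At each increment or decrement, choose $i\in I$ such that $X_i$ has the place required for moving. Such an $i$ exists, because the places represent the counter values and their sum is still below $|I|$. Give $X_j$ the sign $-$, $0$, or $+$ according as $j<i$, $j=i$, or $j>i$. At the $\mathsf{restart}$-child attach the board and labellings for $I\setminus\{i\}$. At the other nodes of the track all signs are $-$. Taking $I=\{1,\dots,n\}$ gives a chain of length $n$.
\end{proof}

\section{The languages associated with a machine}\label{sec:lang}

This section and the next two prove the following statement.

\begin{theorem}\label{thm:gap}
Given $M$ and $k\in\N$, one can compute automata for disjoint languages $L_0,L_1$ of wide trees with these properties.
\begin{enumerate}
\item If $M$ halts, then $L_0$ and $L_1$ have index $(1,3)$.
\item If $M$ does not halt, then for every automaton of index $(0,k)$ there are trees $x\in L_1$ and $z\in L_0$ such that it accepts both or neither.
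\end{enumerate}
\end{theorem}

The construction has three stages. A \emph{test} encodes one bit. A \emph{layer} is a family of parity games whose strategies are recorded in tests. Finally, \emph{links} join layers together.

\subsection{Tests}

Let $D$ be the finite set of pairs (sign, place). A \emph{test} is a board in which every node $u$ has been given additional leaf children $(u,r,e)$, for $r\in\{0,1\}$ and $e\in D$. These are called \emph{cells} and are labelled $\zero$ or $\one$. The cells with a given $r$ form \emph{rail $r$}.

Rail $r$ \emph{covers} a token $X$ if all cells $(u,r,X(u))$ are $\one$. It \emph{stores} $X$ if moreover all its other cells are $\zero$. It is \emph{empty} if all its cells are $\zero$. A rail that stores $X$ covers no other token. For $r\in\{0,1\}$ define two regular sets of tests:
\begin{itemize}
\item $T^\Ev_r$: rail $r$ stores a token and rail $1-r$ is empty.
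\item $T^\Ad_r$: rails $0$ and $1$ store tokens $X_0$ and $X_1$ with $X_r\prec X_{1-r}$.
\end{itemize}
For each player $o$, the sets $T^o_0$ and $T^o_1$ are disjoint. A wide tree \emph{passes} $T^o_r$ if all its selections belong to $T^o_r$.

\subsection{Layers}

Let $\Lambda=\{0,1\}^2$ be the set of \emph{tags}. The first component of a tag $\lambda$ is its \emph{bit}, written $\bit(\lambda)$, and the second is its \emph{mark}. Put $\lambda^\circ=(0,0)$. An \emph{update} is any function $f\colon\Lambda\times\{0,1\}\to\Lambda$.

A \emph{gate} is a node with a letter $(o,i)$, where $o\in\{\Ev,\Ad\}$ is its owner and $i\in\{0,\dots,k+1\}$ its priority. A gate has two \emph{main} directions $0,1$, one \emph{side} direction $f$ for every update $f$, and one direction $\mathsf{test}$. A \emph{main path} is an infinite path of gates that uses only main directions. Its winner is given by the parity condition.

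Let $\Sigma_0$ consist of the gate letters, the board letters with their cell directions, and two leaf letters $\top,\bot$. A \emph{layer} is any wide tree over $\Sigma_0\cup\{\zero,\one\}$.

Suppose that all nodes of a layer that are reachable from the root by main and side directions, including the root, are gates. An \emph{annotation for player $o$} gives each of these gates $u$ a tag $\lambda(u)$, and each of them owned by $o$ a \emph{choice} $c(u)\in\{0,1\}$, subject to three conditions.
\begin{itemize}
\item[(A1)] The main children of $u$ have tag $\lambda(u)$. Its $f$-children have tag $f(\lambda(u),c(u))$ if $o$ owns $u$, and tag $\lambda(u)$ otherwise.
\item[(A2)] The subtrees at the $\mathsf{test}$-children of $u$ pass $T^o_{\bit(\lambda(u))}$.
\item[(A3)] Every main path that starts at a side child and follows the choices is won by $o$.
\end{itemize}
The annotation is \emph{winning} if the main paths that start at the root and follow the choices are also won by $o$. An annotation restricts to an annotation at each main child, and to a winning annotation at each side child.

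Let $A_1$ consist of the one-node layer $\top$ and the layers with a winning annotation for Eve with root tag $\lambda^\circ$. Define $A_0$ in the same way, with $\bot$ and Adam.

\subsection{Links and certificates}

Let $\Sigma=\Sigma_0\cup\{\link\}$, where $\link$ has a single direction. Consider a wide tree $t$ over $\Sigma$ whose root is a link, and a function $\chi$ from its links to $\{0,1\}$. For a node $v$, let $t_\chi(v)$ be the layer obtained from the subtree at $v$ by replacing each topmost link $u$ with the leaf $\zero$ or $\one$, according to $\chi(u)$. We call $\chi$ a \emph{certificate} if the following hold.
\begin{itemize}
\item[(C1)] For every link $u$ and child $v$ of $u$, the layer $t_\chi(v)$ is in $A_{\chi(u)}$.
\item[(C2)] On every branch with infinitely many links, $\chi$ takes both values infinitely often.
\end{itemize}
The language $L_b$ consists of the wide trees that have a certificate with value $b$ at the root. Certificates restrict to subtrees, so the subtree at each link $u$ then belongs to $L_{\chi(u)}$.

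The languages $L_0$ and $L_1$ are disjoint. In a common element, a child of the root would have to be a gate, and a main path from it following the choices of both players would be won by both.

Both languages are effectively MSO-definable. They are also bisimulation invariant. Indeed, bisimilar wide trees map into each other by maps that preserve the root, the letters, and the $d$-child relations. Such a map sends branches to branches and selections to isomorphic selections, so annotations and certificates can be pulled back along it. Hence automata for $L_0$ and $L_1$ can be computed.

\section{Separability by automata of index \texorpdfstring{$(1,3)$}{(1,3)}}\label{sec:sep}

In this section $M$ halts, and $m\ge1$ bounds the lengths of chains.

An automaton on layers is \emph{positive} if $\delta(q,\zero)$ implies $\delta(q,\one)$ for every state $q$. Let $\PP$ be the class of layer languages that are recognised both by a positive automaton of index $(1,3)$ and by a positive automaton of index $(0,2)$. The main step is the following lemma.

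\begin{lemma}\label{lem:positive}
Some $P\in\PP$ contains $A_1$ and is disjoint from $A_0$.
\end{lemma}

\subsection{Zigzags}

The class $\PP$ is closed under finite unions and intersections, and it contains ``the root has letter $a$'' for each $a\in\Sigma_0$. For $K\in\PP$ and a regular set $R$ of words of directions, it also contains
\[
\langle R\rangle K=\text{``some $R$-subtree is in $K$''},\qquad
[R]K=\text{``every $R$-subtree is in $K$''}.
\]
In the first case Eve searches for the subtree with priority $1$. In the second, Adam does so with priority $2$.

For a finite $\Phi\subseteq\PP$, write $s\le_\Phi s'$ if every member of $\Phi$ that contains $s$ also contains $s'$. There are finitely many $\le_\Phi$-upward closed sets. Each is a union of intersections of members of $\Phi$, and so belongs to $\PP$. A \emph{$\Phi$-zigzag} is a finite sequence of layers
\[ s_1\le_\Phi s_2\ge_\Phi s_3\le_\Phi s_4\ge_\Phi\cdots. \]
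Let $\Phi^R$ consist of $\langle R\rangle K$ and $[R]K$ for all $\le_\Phi$-upward closed $K$.

\begin{lemma}\label{lem:transfer}
Let $s_1,\dots,s_n$ be a $\Phi^R$-zigzag and $x$ an $R$-subtree of $s_j$. There is a $\Phi$-zigzag $x_1,\dots,x_n$ with $x_j=x$ in which each $x_i$ is an $R$-subtree of $s_i$.
\end{lemma}

\begin{proof}
Let $s\le_{\Phi^R}s'$. Every $R$-subtree $y$ of $s$ is $\le_\Phi$-below some $R$-subtree of $s'$: use $\langle R\rangle K$, with $K$ the upward closure of $y$. Every $R$-subtree $y'$ of $s'$ is above some $R$-subtree of $s$: use $[R]K$, with $K$ the complement of the downward closure of $y'$. Now extend $x$ in both directions, one position at a time.
\end{proof}

Odd positions of a zigzag belong to Eve and even positions to Adam. Write $o_i$ for the player of position $i$. A word $\lambda_1\cdots\lambda_n$ of tags is \emph{$\Phi$-realisable} if there is a $\Phi$-zigzag $s_1,\dots,s_n$ in which each $s_i$ has a winning annotation for $o_i$ with root tag $\lambda_i$. The word is \emph{realisable} if this holds for every finite $\Phi\subseteq\PP$.

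The next lemma says that the last player in a realisable word can be made to take either choice, while all other choices stay fixed. The reason is that a game in which one player's moves can be predicted is solved by a B\"uchi or a co-B\"uchi automaton.

\begin{lemma}\label{lem:split}
Let $\lambda_1\cdots\lambda_n$ be realisable, with $n\ge2$, and let $J=\{i\le n: o_i=o_n\}$. There are bits $c_i$, for $i\in J\setminus\{n\}$, such that for every bit $c_n$ and every update $f$, replacing $\lambda_i$ by $f(\lambda_i,c_i)$ for all $i\in J$ gives a realisable word.
\end{lemma}

\begin{proof}
It suffices to find, for each $\Phi$, bits for which all the resulting words are $\Phi$-realisable. Indeed, if each of the finitely many bit vectors failed for some $\Phi$, then all of them would fail for the union of these sets.

Fix $\Phi$. Let $\Psi$ be the union of the sets $\Phi^{\{f\}}$ over all updates $f$, together with the languages ``the root has letter $a$'' for all gate letters $a$. Call a layer \emph{$i$-annotated} if it has an annotation for $o_i$ with root tag $\lambda_i$, not necessarily winning. Define two kinds of sets.
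\begin{itemize}
\item $Z$ is the set of last elements of $\Psi$-zigzags $x_1,\dots,x_{n-1}$ in which each $x_i$ is $i$-annotated.
\item $Y_c$, for $c\in\{0,1\}$, is the set of layers whose root is owned by $o_n$ and which have an annotation for $o_n$ with root tag $\lambda_n$ and root choice $c$.
\end{itemize}

\begin{claim}
One of the zigzags defining $Z$ can be prolonged to a $\Psi$-zigzag of length $n$ both by an element of $Y_0$ and by an element of $Y_1$.
\end{claim}

Suppose not. We treat the two players separately.

\emph{Case $o_n=\Ev$.} Let $U_c$ be the $\le_\Psi$-upward closure of $Y_c$. Then $Z\cap U_0\cap U_1=\emptyset$. Let $K$ be the following property of a layer:
\begin{quote}
every main path from the root is won by Eve, or leaves some gate of Eve in a direction $d$ such that the subtree at this gate is in $U_{1-d}$.
\end{quote}
We have $K\in\PP$. Adam chooses the path, together with a run of a B\"uchi word automaton checking that he wins it. When he chooses $d$ at a gate of Eve, she may instead start a positive automaton for $U_{1-d}$ at this gate. Adam loses if he leaves the gates. The new states need only the priorities $\{0,1\}$, or equally $\{2,3\}$.

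Take a zigzag $s_1,\dots,s_n$ that realises the word for $\Psi^{\{0,1\}^*}\cup\{K\}$. A main path in $s_n$ either follows Eve's choices, and is won by her, or leaves a gate in direction $1-c$ where her choice is $c$. In the latter case the subtree at that gate is in $Y_c\subseteq U_c$. So $s_n\in K$.

By Lemma~\ref{lem:transfer}, all $\{0,1\}^*$-subtrees of $s_{n-1}$ are in $Z$. Build a main path in $s_{n-1}$ that follows Adam's choices and, at each gate of Eve, takes a direction $d$ such that the current subtree is not in $U_{1-d}$. Adam wins this path, so $s_{n-1}\notin K$. Since $n$ is odd, $s_n$ is below $s_{n-1}$, a contradiction.

\emph{Case $o_n=\Ad$.} Let $U_c$ be the complement of the $\le_\Psi$-downward closure of $Y_c$. Then $Z\subseteq U_0\cup U_1$. Let $K$ be the property:
\begin{quote}
some main path from the root is won by Eve and, whenever it leaves a gate of Adam in a direction $d$, the subtree at this gate is in $U_{1-d}$.
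\end{quote}
Again $K\in\PP$. Eve chooses the path and a B\"uchi run, using the priorities $\{1,2\}$, and Adam may check each of the required memberships.

Take a zigzag for $\Psi^{\{0,1\}^*}\cup\{K\}$ as before. In $s_{n-1}$ we can follow Eve's choices, and $Z\subseteq U_0\cup U_1$ provides an allowed direction at every gate of Adam. So $s_{n-1}\in K$. In $s_n$, the subtree at a gate on a main path from the root where Adam's choice is $c$ lies outside $U_c$. Hence only the direction $c$ can be allowed there, and Adam wins every allowed path. So $s_n\notin K$. Since $n$ is even, $s_{n-1}$ is below $s_n$, a contradiction. This proves the claim.

Let $x_1,\dots,x_{n-1}$ and $y_0\in Y_0$, $y_1\in Y_1$ be given by the claim. All their roots carry the same letter, so they are all owned by $o_n$. Fix annotations of the $x_i$, and for $i\in J\setminus\{n\}$ let $c_i$ be the root choice in $x_i$. Given $c_n$ and $f$, apply Lemma~\ref{lem:transfer} with $R=\{f\}$ to $x_1,\dots,x_{n-1},y_{c_n}$. This gives a $\Phi$-zigzag of subtrees at $f$-children. By (A1) and (A3), they have winning annotations with the required root tags.
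\end{proof}

\begin{lemma}\label{lem:patterns}
Suppose that $\lambda^\circ\lambda^\circ$ is realisable. Then every word $r_1\cdots r_n\in\{0,1\}^*$ that begins with $00$ is the sequence of bits of a realisable word.
\end{lemma}

\begin{proof}
We use induction on $n\ge2$. Let $n\ge3$, and take a realisable word with bits $r_1\cdots r_{n-1}$. Append a copy of its tag at position $n-2$. The result is realisable, since a zigzag can be prolonged by $s_n=s_{n-2}$.

It remains to set the last bit without changing the others. We apply Lemma~\ref{lem:split} repeatedly. First use the update that keeps the bit and sets the mark to $1$. Next, for each $i\in J\setminus\{n\}$ in turn, obtain bits from the lemma, put $c_n=1-c_i$, and use
\[
f(\lambda,c)=\begin{cases}\lambda&\text{if }c=c_n,\\ (\bit(\lambda),0)&\text{otherwise.}\end{cases}
\]
This clears the mark at $i$, keeps the mark at $n$, and creates no marks. At the end, $n$ is the only position of $J$ with mark $1$. Finally, use the update that sets the bit to $r_n$ in tags with mark $1$ and fixes the other tags.
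\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:positive}]
The \emph{height} of a token is the largest length of a chain that ends in it. It lies in $\{1,\dots,m\}$. For $r\in\{0,1\}$ and $h\le m$, let $H^{\ge}_{r,h}$ and $H^{\le}_{r,h}$ be the sets of tests whose rail $r$ covers some token of height at least $h$, and at most $h$, respectively. These sets of finite trees are MSO-definable and closed under changing $\zero$ to $\one$. Let $\Phi$ consist of the languages
\[
\text{``some selection is in $H^{\ge}_{r,h}$''}\quad\text{and}\quad
\text{``every finite selection is in $H^{\le}_{r,h}$''}.
\]
They belong to $\PP$. For the first, run a nondeterministic top-down automaton on finite trees with priority $1$, and let Eve select the children. Allowing every state that accepts $\zero$ to accept $\one$ does not change the language. For the second, apply the same construction to the complement of $H^\le_{r,h}$, with $\zero$ and $\one$ exchanged, and take the dual.

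If rail $r$ stores a token in every selection of $x$, let $h_r(x)$ be the largest height of these tokens. When $x\le_\Phi y$ and both $h_r(x)$ and $h_r(y)$ are defined, the two kinds of languages in $\Phi$ give $h_r(x)=h_r(y)$. When $y$ passes $T^\Ad_r$, we have $h_r(y)<h_{1-r}(y)$.

Suppose that $\lambda^\circ\lambda^\circ$ is realisable. By Lemma~\ref{lem:patterns}, so is a word of length $2m$ with bits $00110011\cdots$. Realise it for $\Phi^{\{\mathsf{test}\}}$. Lemma~\ref{lem:transfer} and (A2) give a $\Phi$-zigzag $x_1,\dots,x_{2m}$ whose members pass $T^\Ev_0,T^\Ad_0,T^\Ev_1,T^\Ad_1,T^\Ev_0,\dots$ in this order. Therefore
\[
h_0(x_2)<h_1(x_2)=h_1(x_3)=h_1(x_4)<h_0(x_4)=h_0(x_5)=h_0(x_6)<\cdots.
\]
These are $m$ successive strict inequalities in $\{1,\dots,m\}$, which is impossible.

Hence $\lambda^\circ\lambda^\circ$ is not $\Psi$-realisable for some $\Psi$. This means that the $\le_\Psi$-upward closure of $A_1\setminus\{\top\}$ is disjoint from $A_0\setminus\{\bot\}$. To obtain $P$, intersect this closure with ``the root is a gate'' and add $\top$.
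\end{proof}

\subsection{From layers to linked trees}

\begin{lemma}\label{lem:loop}
There are disjoint languages $S_0\supseteq L_0$ and $S_1\supseteq L_1$ of index $(1,3)$, all of whose members have a link at the root.
\end{lemma}

\begin{proof}
Take $P$ from Lemma~\ref{lem:positive}. Let $\Aut_1$ be a positive automaton of index $(1,3)$ for $P$, and let $\Aut_0$ be the dual of a positive automaton of index $(0,2)$ for $P$. Then $\Aut_b$ has index $(1,3)$ and accepts every layer in $A_b$, and no layer is accepted by both automata. Identifying bits with the corresponding leaves, every state of $\Aut_b$ that accepts the leaf $1-b$ also accepts the leaf $b$.

To \emph{restart} at a link means that Adam picks a child, and $\Aut_b$ is started there from a fresh copy of its initial state, with priority $3$. The automaton for $S_b$ checks that the root is a link and restarts. When it meets another link in a state $q$, it accepts if $q$ accepts both leaves, rejects if $q$ accepts neither, and otherwise restarts.

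Let $\chi$ be a certificate of $t$ with value $b$ at the root. After a restart at a link of value $b$, with Adam picking the child $v$, Eve follows a winning strategy for $\Aut_b$ on $t_\chi(v)$. If the play meets a link, she either wins at once or restarts at a link of value $b$. By (C2) there are only finitely many restarts, so she wins. Thus $L_b\subseteq S_b$.

Suppose that Eve has winning strategies $\sigma_0$ and $\sigma_1$ for the two automata on the same $t$. Fix a child $v$ of the root. Let $X_b$ be the set of topmost links in the subtree at $v$ at which some play of $\sigma_b$ restarts. If $X_0$ and $X_1$ were disjoint, we could choose $\chi$ with value $b$ on $X_b$ for both $b$. Then $\sigma_b$ would show that $\Aut_b$ accepts $t_\chi(v)$ for both $b$, which is impossible.

So both strategies have plays that restart at a common link. Repeat the argument from that link, with the continuations of these two plays. In the limit we get a play of $\sigma_1$ with infinitely many restarts. It sees priority $3$ infinitely often, a contradiction.
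\end{proof}

\subsection{From separability to membership}

\begin{proof}[Proof of Theorem~\ref{thm:gap}(1)]
First suppose that $\chi$ is written into the letters of the links. We show that ``$\chi$ is a certificate'' has index $(1,3)$.

Let $f_*(\lambda,c)=(c,0)$. In any annotation for $o$, conditions (A1) and (A2) force the choice at a gate of $o$: it is $1$ exactly when some $f_*$-child has a $\mathsf{test}$-child whose subtree passes $T^o_1$. Decorate each gate with this bit, for both players, and each node $v$ with the list of sets $T^o_r$ that $t_\chi(v)$ passes. These properties are built from automata on finite trees and from the absence of infinite branches in a layer. They and their complements have index $(1,2)$.

Given the decoration, tags are computed deterministically from the top down. The required shape of the layers, conditions (A2) and (A3), the winning condition at their roots, and (C2) then together say that every branch satisfies a fixed $\omega$-regular condition. Lemma~\ref{lem:basic} gives index $(1,3)$.

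Now remove $\chi$ from the input. In any certificate, the subtree at a link $u$ belongs to $L_{\chi(u)}\subseteq S_{\chi(u)}$. Hence $t\in L_b$ if and only if the root is a link, the subtree at every link lies in $S_0\cup S_1$, and the function that records which of the two it lies in is a certificate with value $b$ at the root. Apply Lemma~\ref{lem:basic}(2) to the disjoint languages $S_0$, $S_1$, and ``the root is not a link''.
\end{proof}

\section{Inseparability by automata of index \texorpdfstring{$(0,k)$}{(0,k)}}\label{sec:insep}

In this section $M$ does not halt, and we use only trees. Fix an automaton $\Sep$ over $\Sigma$ of index $(0,k)$, with set of states $Q$. Write $x\sim y$ if $\Sep$ accepts $x$ and $y$ from the same states. We must find $x\in L_1$ and $z\in L_0$ with $x\sim z$.

\subsection{Equivalent contexts}

A \emph{context} is a tree over $\Sigma\cup\{\zero,\one\}$ whose root letter is in $\Sigma$. The leaves $\zero$ and $\one$ are its \emph{holes}, and their labels are their \emph{colours}. The \emph{outcome} of a play that reaches a hole consists of the colour of the hole, the current state, and the largest priority seen.

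Let $q\in Q$ and $E\subseteq\{\zero,\one\}\times Q\times\{0,\dots,k\}$. A context \emph{satisfies} $(q,E)$ if Eve can play from $q$ so that every play either is won by her without reaching a hole, or reaches a hole with outcome in $E$. This property has index $(0,k)$, since the largest priority can be kept in the state. Write $C\equiv C'$ if the two contexts satisfy the same pairs. There are finitely many classes, and each is a Boolean combination of languages of index $(0,k)$.

\begin{lemma}\label{lem:subst}
Let $\RR$ be a set of pairs of trees. Suppose that each $(x,y)\in\RR$ satisfies one of the following.
\begin{enumerate}
\item $x\sim y$.
\item The trees $x$ and $y$ arise from contexts $C\equiv C'$ by putting trees $x_u$ in the holes $u$ of $C$ and trees $y_v$ in the holes $v$ of $C'$, where $(x_u,y_v)\in\RR$ whenever $u$ and $v$ have the same colour.
\end{enumerate}
Then $x\sim y$ for all $(x,y)\in\RR$.
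\end{lemma}

\begin{proof}
By symmetry, it suffices to turn a winning strategy $\sigma$ on $x$ from $q$ into one on $y$ from $q$. In case (1) such a strategy exists. In case (2), let $E$ be the set of outcomes of plays of $\sigma$ in $C$. Then $C$ satisfies $(q,E)$, hence so does $C'$, and Eve plays accordingly in $C'$. If she reaches a hole $v$, she picks a play of $\sigma$ with the same outcome, ending in a hole $u$. She repeats the procedure for $(x_u,y_v)$, with the continuation of $\sigma$ after that play.

If the procedure is repeated finitely often, she wins in its last stage. Otherwise the chosen pieces form an infinite play of $\sigma$. The two plays are then divided into segments with the same largest priorities, so she wins as well.
\end{proof}

\subsection{Two layers that look alike}

We first choose games. Given a parity game $G$ as in Theorem~\ref{thm:strict}, let $\widehat G$ be the context obtained by turning its nodes into gates, with holes $\zero$ as $\mathsf{test}$-children and holes $\one$ as side children. An automaton reading $\widehat G$ can be simulated on $G$ with the same priorities. By Theorem~\ref{thm:strict}, the class of $\widehat G$ cannot determine the winner of $G$. So there are games $G_\Ev$ won by Eve and $G_\Ad$ won by Adam with
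\[ \widehat G_\Ev\equiv\widehat G_\Ad. \]
Fix winning strategies $c_\Ev$ and $c_\Ad$ in them, viewed as functions from nodes to directions.

Next we choose tests. For a token $X$ on a board, let $C_r(X)$ be the test that stores $X$ in rail $r$ and has the other rail empty. This is a context. By Lemma~\ref{lem:chains} and the pigeonhole principle, some board has tokens $X\prec Y$ with
\begin{equation}\label{eq:tests}
C_0(X)\equiv C_0(Y)\quad\text{and}\quad C_1(X)\equiv C_1(Y).
\end{equation}
Put $p^\Ev_r=C_r(X)$. Let $p^\Ad_r$ store $X$ in rail $r$ and $Y$ in rail $1-r$. Then $p^o_r\in T^o_r$ for all $o$ and $r$.

Define layers $s^o_\lambda$ by simultaneous unfolding. To obtain $s^o_\lambda$, start from $\widehat G_o$ and put $p^o_{\bit(\lambda)}$ at every $\mathsf{test}$-child. At the $f$-child of a gate $u$ put $s^o_{\lambda'}$, where $\lambda'=f(\lambda,c_o(u))$ if $o$ owns $u$, and $\lambda'=\lambda$ otherwise. By construction, $s^\Ev_{\lambda^\circ}\in A_1$ and $s^\Ad_{\lambda^\circ}\in A_0$.

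Write $s[x,z]$ for the result of putting $x$ in place of every $\one$ of $s$, and $z$ in place of every $\zero$. Define
\[
\alpha(x,z)=\link\big(s^\Ev_{\lambda^\circ}[x,z]\big),\qquad
\beta(x,z)=\link\big(s^\Ad_{\lambda^\circ}[x,z]\big).
\]
Both operations respect $\sim$, by Lemma~\ref{lem:subst}.

\begin{lemma}\label{lem:sim}
Let $\DD$ be a set of pairs of trees, each of the form
\[
\big(\alpha(\tilde x,z),\ \beta(x,\tilde z)\big)\quad\text{with }(x,z)\in\DD,\quad \tilde x\sim x,\quad \tilde z\sim z.
\]
Then the two trees in each pair of $\DD$ are $\sim$-equivalent.
\end{lemma}

\begin{proof}
Let $\RR$ be the least symmetric relation that contains $\sim$, the set $\DD$, and all pairs
\[
\big(s^\Ev_\lambda[\tilde x,z],\ s^\Ad_{\lambda'}[x,\tilde z]\big)
\quad\text{and}\quad
\big(p^\Ev_r[\tilde x,z],\ p^\Ad_{r'}[x,\tilde z]\big),
\]
where $(x,z)\in\DD$, $\tilde x\sim x$, $\tilde z\sim z$, and $\lambda,\lambda',r,r'$ are arbitrary. We check the hypothesis of Lemma~\ref{lem:subst}. As it is symmetric, we need not consider the reversed pairs.

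For a pair in $\DD$, use on both sides a single link above a hole. For a displayed pair of the first kind, use $\widehat G_\Ev\equiv\widehat G_\Ad$. The side holes give pairs of the first kind, and the test holes give pairs of the second kind.

For a pair of the second kind, let $X'\in\{X,Y\}$ be the token stored in rail $r$ of $p^\Ad_{r'}$. Use the contexts $p^\Ev_r=C_r(X)$ and $C_r(X')$, which are equivalent by~\eqref{eq:tests}. The tree $p^\Ad_{r'}[x,\tilde z]$ arises from $C_r(X')$ by putting $x$ in all holes $\one$, and either $x$ or $\tilde z$ in each hole $\zero$. The pairs to check are therefore $(\tilde x,x)$, $(z,\tilde z)$, and $(z,x)$. All three are in $\RR$.
\end{proof}

\subsection{Closing the recursion}

The solution of $x=\alpha(x,z)$, $z=\beta(x,z)$ satisfies $x\sim z$ by Lemma~\ref{lem:sim}, but its intended certificate violates (C2). We must cut the branches of constant value without changing the $\sim$-classes.

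\begin{proof}[Proof of Theorem~\ref{thm:gap}(2)]
Extend $\sim$ to pairs componentwise, and let $N$ be the number of classes of pairs. Put $F(u,w)=(\alpha(u,w),\beta(u,w))$ and $\pi=(N+1)!$. A map on $N$ elements reaches a cycle within $N$ steps, and the length of every cycle divides $\pi$. Hence
\begin{equation}\label{eq:period}
F^\pi\big(F^{\pi-1}(u,w)\big)\sim F^{\pi-1}(u,w)\qquad\text{for all trees }u,w.
\end{equation}
Define trees by the finite system of equations
\begin{align*}
(x_0,z_0)&=\big(\link(\top),\ \link(\bot)\big),\\
(x_{i+1},z_{i+1})&=F^{\pi-1}\big(\alpha(x_i,z),\ \beta(x,z_i)\big)\qquad(0\le i\le N),
\end{align*}
where $x$ and $z$ stand for $x_{N+1}$ and $z_{N+1}$. Every unknown on a right-hand side occurs below a link, so the system has a unique solution.

\emph{We show that $x\in L_1$ and $z\in L_0$.} Give the pair $(x_0,z_0)$ rank $0$. For $0\le i\le N$ and $0\le j<\pi$, give the pair $F^j(\alpha(x_i,z),\beta(x,z_i))$ rank $i\pi+j+1$. In particular, $(x_i,z_i)$ has rank $i\pi$. In the unfolding of the system, each link arises as the root of a component of one of these pairs. Give it the rank of that pair. Let $\chi$ be $1$ on first components and $0$ on second components.

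Throughout the system, the first argument of $\alpha$ or $\beta$ is a first component, and the second argument is a second component. So the layer below a link of value $1$ is $s^\Ev_{\lambda^\circ}$ or $\top$, and the layer below a link of value $0$ is $s^\Ad_{\lambda^\circ}$ or $\bot$. This is (C1). If two consecutive links on a branch have the same value, the rank drops by one from the first to the second. This gives (C2).

\emph{We show that $x\sim z$.} With $x$ and $z$ now fixed, put
\[ H(u,w)=F^{\pi-1}\big(\alpha(u,z),\ \beta(x,w)\big). \]
This map acts on the $N$ classes of pairs. The pair $(x,z)$ is a value of $F^{\pi-1}$, so \eqref{eq:period} gives $H(x,z)=F^\pi(x,z)\sim(x,z)$. Thus its class is a fixed point of $H$. The class of $(x_N,z_N)=H^N(x_0,z_0)$ lies on a cycle of $H$, and $H$ maps it to this fixed point. Therefore
\[ (x_N,z_N)\sim(x,z). \]
Now let
\[ \DD=\big\{F^j\big(\alpha(x_N,z),\ \beta(x,z_N)\big) : 0\le j<\pi\big\}. \]
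The pair for $j=\pi-1$ is $(x,z)$. The pair for $j=0$ has the form required in Lemma~\ref{lem:sim}, with $\tilde x=x_N$ and $\tilde z=z_N$. Every other pair is the image under $F$ of the preceding one, so it has that form too. Hence $x\sim z$.
\end{proof}

\section{Recognisability by weak automata}\label{sec:weak}

In this section all languages consist of trees.

\begin{theorem}\label{thm:weakgap}
Given $M$ and $n\ge3$, one can compute a weak automaton for a language $K_n$ such that $K_n\in\Pi^w_n$ if $M$ halts, and $K_n$ is $\mathbf\Sigma^0_n$-hard otherwise.
\end{theorem}

\subsection{Atoms and forks}

A \emph{pattern} is a board in which every node carries a colour in $\{0,1\}$ and two binary cells. The cells code signs: $00$ stands for $-$, $01$ for $0$, and $11$ for $+$. Write $y\sqsubseteq y'$ if the two patterns have the same coloured board and $y$ is below $y'$ in every cell. Let $V_r$ be the regular set of patterns that code the signs of some token which moves only at nodes of colour $r$.

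Suppose that $y\sqsubseteq y'$, with $y\in V_r$ and $y'\in V_{1-r}$. The witnessing tokens never move at the same node, and their signs are ordered pointwise. So the first is $\prec$-below the second. In particular $V_0\cap V_1=\emptyset$, since $\prec$ is irreflexive and depends only on signs.

An \emph{alternating chain} is a sequence $y_1\sqsubseteq\dots\sqsubseteq y_j$ with $y_i\in V_{i\bmod2}$. By Lemma~\ref{lem:chains}, these chains have bounded length if $M$ halts. Otherwise they are arbitrarily long: take a chain $X_1\prec\dots\prec X_j$ and give colour $i\bmod2$ to the nodes at which $X_i$ moves.

The \emph{level} of a pattern $y$ is the largest length, possibly $0$, of an alternating chain all of whose members are $\sqsubseteq y$. We have
\begin{equation}\label{eq:level}
y\in V_r\quad\Longrightarrow\quad\text{the level of $y$ is congruent to $r$ modulo $2$},
\end{equation}
since otherwise $y$ would prolong a longest chain.

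An \emph{atom} is a tree that consists of a coloured board with two further subtrees at each node, one for each cell. We add unary letters $\circ$ and $\bullet$ to the alphabet, and read a cell as $1$ if its subtree contains $\bullet$. An atom has \emph{value} $r$ if the pattern read in this way is in $V_r$. Its \emph{level} is that of the pattern. Trees that are not atoms have level $0$ and no value.

Being an atom is in $\Sigma^w_1$. For each $j$, so is ``the level is at least $j$''. This is a regular upward closed property of patterns, so Eve can guess a run on the finite board and verify only the cells that she claims to be $1$. For an arbitrary regular set of patterns, the corresponding set of atoms is in $\Sigma^w_2$, as cells equal to $0$ are verified with priority $2$. Applying this to the complement of $V_r$ shows that having value $r$ is in $\Pi^w_2$.

Add a letter with three directions, $0$, $1$, and $\mathsf{atom}$. A \emph{frame} is a tree $t$ in which all nodes $v\in\{0,1\}^*$ carry this letter. Let $t_v$ be the subtree at the $\mathsf{atom}$-child of $v$. Below, nodes range over $\{0,1\}^*$ and $\le$ is the prefix order. A node $u$ is a \emph{fork} if $t_{urw}$ has value $r$ for all $r\in\{0,1\}$ and $w\in\{0,1\}^*$. Define
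\[ K_3=\{\text{frames in which every node is $\le$-comparable with a fork}\}. \]
Being a fork is a $\Pi^w_2$ property of the subtree. A weak automaton for $K_3$ lets Adam descend with priority $0$. At each node, Eve either claims that it is a fork, or lets Adam choose between continuing and asking her to find a fork below. So $K_3\in\Pi^w_4$, effectively.

\subsection{The third level}

\begin{lemma}\label{lem:weakeasy}
If $M$ halts, then $K_3\in\Pi^w_3$.
\end{lemma}

\begin{proof}
Let $m$ bound the levels. For a node $w$ of a frame, let $\ell(w)$ be the largest level of $t_{w'}$ over $w'\ge w$. We claim that a frame is in $K_3$ if and only if, for every node $v$ with no fork $u\le v$, there is $j\le m$ such that:
\begin{itemize}
\item[(a)] some $w\ge v$ has $\ell(w)\le j$;
\item[(b)] for every $w\ge v$ with $\ell(w)\le j$, there is a fork $u$ with $v\le u\le w$.
\end{itemize}
Conditions (a) and (b) together give a fork extending $v$, which proves one implication.

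Conversely, take a frame in $K_3$ and such a node $v$. Let $j=\min_{w\ge v}\ell(w)$, so that (a) holds. Consider $w\ge v$ with $\ell(w)\le j$. Then $\ell(w')=j$ for all $w'\ge w$. If some $u\ge w$ were a fork, there would be an atom of level $j$ and value $0$ under $u0$, and an atom of level $j$ and value $1$ under $u1$. This contradicts~\eqref{eq:level}. So a fork comparable with $w$ is a prefix of $w$. It is not a prefix of $v$, and (b) follows.

The property $\ell\le j$ is in $\Pi^w_1$, so (a) is in $\Sigma^w_2$. Condition (b) is in $\Pi^w_2$: Adam descends with priority $0$, and at each node Eve either claims a fork, or lets him choose between continuing and checking $\ell>j$. The outer quantifier over $v$ is handled by the same descent, with the check replaced by the finite disjunction over $j$ of (a) and (b). Being a frame is in $\Pi^w_1$. The resulting weak automaton uses the priorities $\{0,1,2\}$.
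\end{proof}

\begin{lemma}\label{lem:weakhard}
If $M$ does not halt, then $K_3$ is $\mathbf\Sigma^0_3$-hard.
\end{lemma}

\begin{proof}
The set $W=\{\xi\in\N^\N:\liminf\xi<\infty\}$ is $\mathbf\Sigma^0_3$-complete~\cite[Section~23.A]{Kechris}. Fix an injective pairing function with $\langle a,s\rangle\ge\max(a,s)$. For $\xi\in\N^\N$ and $l\in\N$, put $j_l=\langle a,s\rangle$, where $a=\min_{i\ge l}\xi(i)$ and $s\le l$ is least such that $\xi(i)\ge a$ for all $s\le i<l$. For a node $v=v_0\cdots v_{l-1}$, define
\[
\varphi_v(\xi)=\begin{cases}v_{j_l}&\text{if }j_l<l,\\0&\text{otherwise.}\end{cases}
\]

We build, continuously in $\xi$, an atom $t_v$ with value $\varphi_v(\xi)$. Define the approximation $\varphi^\tau_v(\xi)$ in the same way as $\varphi_v(\xi)$, but with $a=\min_{l\le i\le l+\tau}\xi(i)$. It depends on finitely many entries of $\xi$, and it converges to $\varphi_v(\xi)$. As $\tau$ grows, $a$ does not increase, and the approximation is $0$ while $a\ge l$. So it changes at most $l$ times.

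Fix an alternating chain $y_1\sqsubseteq\dots\sqsubseteq y_{l+2}$. Choose $i_0\in\{1,2\}$ of parity $\varphi^0_v(\xi)$. Put $i_{\tau+1}=i_\tau+1$ when the approximation changes, and $i_{\tau+1}=i_\tau$ otherwise. The atom $t_v$ has the coloured board of the chain. Each cell holds an infinite word whose letter at position $\tau$ is $\bullet$ if that cell is $1$ in $y_{i_\tau}$, and $\circ$ otherwise. The pattern read from $t_v$ is $y_{\lim i_\tau}$, so its value is $\varphi_v(\xi)$. Together these atoms form a frame that depends continuously on $\xi$.

Let $\xi\in W$. Put $a=\liminf\xi$, let $s$ be least such that $\xi(i)\ge a$ for all $i\ge s$, and put $j=\langle a,s\rangle$. Then $j_l=j$ for all $l>j$. Hence every node of length $j$ is a fork, and the frame is in $K_3$.

Let $\xi\notin W$. Then $j_l$ tends to infinity. For each node $u$, the atom $t_{u10^i}$ therefore has value $0$ for all large $i$. So there is no fork, and the frame is not in $K_3$.
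\end{proof}

\subsection{Higher levels}

\begin{proof}[Proof of Theorem~\ref{thm:weakgap}]
Lemmas~\ref{lem:weakeasy} and~\ref{lem:weakhard} give the case $n=3$. Add a new binary letter. Let $K_{n+1}$ consist of the trees in which, for some $i$, the nodes $1^0,\dots,1^i$ carry this letter and the subtree at $1^i0$ is not in $K_n$. A weak automaton for $K_{n+1}$ can be computed from one for $K_n$.

If $K_n\in\Pi^w_n$, then $K_{n+1}\in\Sigma^w_n\subseteq\Pi^w_{n+1}$. If $K_n$ is $\mathbf\Sigma^0_n$-hard, then its complement is $\mathbf\Pi^0_n$-hard. Every countable union of $\mathbf\Pi^0_n$ sets then reduces to $K_{n+1}$, by using the subtree at $1^i0$ for the $i$-th set.
\end{proof}

\section{Undecidability}\label{sec:undec}

We now derive the theorems stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:alt}]
After an even shift, an index with at least three priorities either contains $(1,3)$ or equals $(0,2)$. Choose $k$ at least as large as its top priority, and apply Theorem~\ref{thm:gap} to $M$ and $k$. In the first case let $L=L_1$. In the second let $L$ be the complement of $L_1$.

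If $M$ halts, then $L$ has the given index over wide trees, and hence over trees. If $M$ does not halt, then $L$ does not have that index even over trees, because it contains exactly one of any two trees $x\in L_1$ and $z\in L_0$. Section~\ref{sec:enc} transfers both conclusions to binary trees and to transition systems. The statement about the $\mu$-calculus follows from the correspondence between its levels and indices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:weak}]
Take $K_n$ from Theorem~\ref{thm:weakgap}. If $M$ halts, then $K_n\in\Pi^w_n\subseteq\mathbf\Pi^0_n$. Otherwise $K_n$ is $\mathbf\Sigma^0_n$-hard, so it is in neither class. Section~\ref{sec:enc} transfers this to binary trees.
\end{proof}

Inclusion of regular tree languages is decidable, so membership and separability for each of these indices can be semi-decided by enumerating automata. These problems are therefore complete for the recursively enumerable sets. It also follows that, unlike for deterministic and game automata~\cite{CS}, no computable function of the input bounds the size of a smallest separator of the required index.

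\end{document}
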